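\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Free Energy of the Quantum Elastic Manifold in High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

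\begin{document}

\begin{abstract}
The quantum elastic manifold is a system of harmonically coupled quantum particles in Gaussian random potentials. Its replica solution was proposed in 1996 by Giamarchi and Le Doussal and, for one particle, by Goldschmidt. We compute the free energy at every temperature, and the ground state energy, as the number of components tends to infinity. The formula has the predicted structure: the order parameter is stationary in imaginary time, replica symmetry breaking is confined to the static mode, and the other modes solve the predicted self-energy equation. We also identify the condition that selects the correct solution. The proof uses a TAP representation for spherical spin glasses with constrained overlaps and reflection positivity in imaginary time.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{MP}, M\'ezard and Parisi used the replica method to solve the classical elastic manifold in a random medium, in the limit where the number $N$ of components is large. Their free energy was obtained rigorously by Ben Arous and Kivimae \cite{BK}. The quantum model was treated by Giamarchi and Le Doussal \cite{GL}, and the case of one particle by Goldschmidt \cite{Go}. Their calculations assume that the overlap of a path with itself depends only on the time difference, and that the overlap of two different paths does not depend on time. The result is expected to be exact as $N\to\infty$. To our knowledge this has not been proved, even for one particle.

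We prove a formula with exactly this structure. It is the sum of a classical ground state energy in a smoothed potential and an explicit functional of one stationary covariance, maximized under an explicit stability condition. It holds for every finite elastic network, at every temperature and every strength of the disorder.

The model has several interpretations. For one particle it is a Schr\"odinger operator with a Gaussian potential in a harmonic trap, and we obtain its lowest eigenvalue to leading order in the dimension. Through the Feynman--Kac formula it is a ring polymer in a frozen medium, as in \cite{EM}. For a general network it is a classical manifold with columnar disorder \cite{GL}.

After time is discretized, the model becomes a system of spherical spin glasses with constrained overlaps. Such systems were studied in \cite{PT}. Their free energy was found by Ko \cite{Ko} for even mixtures, and general spherical vector models were treated recently by H.-B. Chen \cite{Ch}. These formulas involve a self-overlap matrix and a path of matrices, and they do not show that either has any symmetry. The same difficulty arises for Ising spin glasses in a transverse field, where operator-valued formulas were proved in \cite{AB,MW1}. For the quantum Sherrington--Kirkpatrick model, Manai and Warzel simplified the order parameter assuming that the self-overlap is self-averaging \cite{MW1}, or after adding a self-overlap correction to the model \cite{MW2}. Our main contribution is to carry out such a reduction for the elastic manifold, with no assumption or correction of this kind.

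We do not use a Parisi formula. We extend the TAP approach of Subag \cite{S1,S2} to matrix overlaps, and combine it with the Gaussian domination and chessboard estimates of \cite{FSS,FILS}. A TAP formula for constrained copies of the $2$-spin model was proved in \cite{BFK}, and a quantum TAP method was proposed in \cite{BC}.

\section{Model Description}

Fix a finite set $\Omega$, a mass $M>0$, and a real positive definite $\Omega\times\Omega$ matrix $L$. The standard example is $L=\mu-\Delta$ on a discrete torus, and $|\Omega|=1$ describes one particle. Let $(V_x)_{x\in\Omega}$ be independent centered Gaussian fields on $\R^N$ with
\begin{equation}\label{eq:cov}
\E V_x(u)V_x(v)=NB\Big(\frac{\|u-v\|^2}{2N}\Big),\qquad B(r)=\int_{[0,\infty)} e^{-\lambda r}\,\nu(d\lambda).
\end{equation}
By Schoenberg's theorem, every isotropic covariance valid in all dimensions has this form. We assume $\int(1+\lambda^2)\,\nu(d\lambda)<\infty$. On $L^2((\R^N)^\Omega)$ consider
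\[
\cH_0=-\frac1{2M}\sum_{x}\Delta_{u_x}+\frac12\sum_{x,y}L_{xy}\,u_x\cdot u_y,\qquad \cH=\cH_0-\sum_xV_x(u_x).
\]
The fields are continuous and grow more slowly than any power, so $e^{-\beta\cH}$ is trace class. By the Feynman--Kac formula,
\begin{equation}\label{eq:Z}
Z_N(\beta):=\frac{\tr e^{-\beta\cH}}{\tr e^{-\beta\cH_0}}=\E_0\exp\sum_x\int_0^\beta V_x(u_x(t))\,dt .
\end{equation}
Under $\E_0$, the $N$ coordinates of $u$ are independent $\beta$-periodic centered Gaussian processes in $\R^\Omega$ with covariance $G(s-t)$, where
\[
G(t)=\frac1\beta\sum_{\omega}e^{i\omega t}\hat G(\omega),\qquad \hat G(\omega)=(M\omega^2+L)^{-1},\qquad \omega\in\frac{2\pi}\beta\Z .
\]
The free energy is $F_N(\beta)=N^{-1}\E\log Z_N(\beta)$.

\subsection{The Limit of the Free Energy}

We first define the classical term. For $a\in(0,\infty)^\Omega$, let $V_x^a$ be independent fields as in \eqref{eq:cov}, with $B$ replaced by $B(a_x+\cdot)$. For an $\Omega\times\Omega$ matrix $q\succeq0$, set
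\begin{equation}\label{eq:e}
e(q,a)=\lim_{N\to\infty}\frac1N\E\max_{m:\ m_x\cdot m_y=Nq_{xy}}\sum_xV^a_x(m_x),\qquad
\sE(a)=\sup_{q\succeq0}\Big(e(q,a)-\frac12\tr Lq\Big).
\end{equation}
The limit exists by Lemma~\ref{lem:E}. Up to sign, $\sE(a)$ is the ground state energy of the classical manifold in the smoothed potentials.

The order parameter is a stationary covariance $A(t)=\beta^{-1}\sum_\omega e^{i\omega t}\hat A(\omega)$. Here the $\hat A(\omega)$ are positive definite Hermitian $\Omega\times\Omega$ matrices with $\hat A(-\omega)=\overline{\hat A(\omega)}$, and we require that
\[
\sS(A)=\frac12\sum_\omega\Big(\tr \hat G(\omega)^{-1}\hat A(\omega)-|\Omega|-\log\det \hat G(\omega)^{-1}\hat A(\omega)\Big)<\infty .
\]
This forces $\hat A\preceq C\hat G$, so $A$ is continuous. Put $a_x=A_{xx}(0)$ and
\[
B_a(r)=B(a-r)-B(a)+B'(a)r,\qquad \kappa(\rho)=-\tr\big(\rho+\log(1-\rho)\big).
\]
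We also write $A$ for the operator on real $L^2(\Omega\times[0,\beta))$ with kernel $A_{xy}(s-t)$. We call $A$ \emph{stable} if
\begin{equation}\label{eq:stable}
\sum_x\int_0^\beta\!\!\int_0^\beta B_{a_x}\big((A^{1/2}\rho A^{1/2})_{xx}(s,t)\big)\,ds\,dt\le\kappa(\rho)
\end{equation}
for every symmetric operator $0\preceq\rho\prec1$ supported on finitely many frequencies. Define
\begin{equation}\label{eq:P}
\sP_\beta(A)=\beta\sE(a)+\frac\beta2\sum_x\int_0^\beta B_{a_x}(A_{xx}(t))\,dt-\sS(A).
\end{equation}

\begin{theo}\label{theo:main}
For every $\beta>0$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}F_N(\beta)=P(\beta):=\max_{A\text{ stable}}\sP_\beta(A),
\end{equation}
and $N^{-1}\log Z_N(\beta)\to P(\beta)$ almost surely. The maximum is attained at some $A$ for which there are real numbers $(\sigma_x)_{x\in\Omega}$ such that, for all $\omega$,
\begin{equation}\label{eq:SD}
\hat A(\omega)^{-1}=M\omega^2+L+\diag\Big(\sigma_x+\int_0^\beta(1-\cos\omega t)\big[B'(a_x)-B'(a_x-A_{xx}(t))\big]dt\Big).
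\end{equation}
\end{theo}

\begin{cor}\label{cor:gs}
The lowest eigenvalue $E_N$ of $\cH$ satisfies, almost surely,
\[
\lim_{N\to\infty}\frac{E_N}N=\frac12\tr (L/M)^{1/2}-\lim_{\beta\to\infty}\frac{P(\beta)}\beta .
\]
\end{cor}

\noindent\textbf{Remark.} Equation \eqref{eq:SD} is the equation for the frequency-dependent self-energy in the replica calculation. All replica symmetry breaking is contained in $\sE$. For one particle and compactly supported $\nu$, the formula of Chen and Sen \cite{CS} gives
\[
e(q,a)=\frac12\inf_w\Big(-B'(a+q)w(0)+\int_0^q\Big[B''(a+q-s)w(s)+\frac1{w(s)}\Big]ds\Big),
\]
where $w$ ranges over positive, concave, nonincreasing functions on $[0,q]$.

\medskip
\noindent\textbf{Remark.} The constraint \eqref{eq:stable} cannot be dropped. Take $|\Omega|=1$, $B$ nonconstant, $\hat A(0)=\beta$, and $\hat A(\omega)=\hat G(\omega)$ for $\omega\ne0$. Then $\sP_\beta(A)$ grows like $\beta^2$, whereas $P(\beta)=O(\beta)$.

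\medskip
\noindent\textbf{Remark.} The symmetry we prove is in imaginary time. We do not claim that the maximizer is unique, or that it is invariant under the symmetries of $\Omega$.

\subsection{Outline of the Paper}
Section~\ref{sec:copies} introduces copies with constrained overlaps. Section~\ref{sec:stab} shows that stability characterizes the regime in which their free energy is annealed. Section~\ref{sec:tap} splits any such free energy into a ground state energy and an annealed term. Section~\ref{sec:rp} proves that, in discrete time, this splitting can be chosen with a static center and stationary fluctuations. Section~\ref{sec:limit} removes the discretization.

\section{Copies with Constrained Overlaps}\label{sec:copies}

Let $\cI$ be a set of size $d$. We view $X\in(\R^N)^\cI$ as an $N\times d$ matrix and write $R(X,X')=X^\tp X'/N$. For $Q\succeq0$, let $\lambda_Q$ be the rotation invariant probability measure on $S_N(Q)=\{X:R(X,X)=Q\}$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Euclidean inner product and norm of matrices, $1$ or $1_k$ for the identity, and $\J_k$ for the $k\times k$ matrix of ones.

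A \emph{mixture} is a function $\xi(R)=\sum_{i,j}\xi_{ij}(R_{ij})$, where each $\xi_{ij}(r)=\sum_{p\ge0}c_p(i,j)r^p$ is entire and convex on $\R$, and each matrix $c_p$ is positive semidefinite. It is \emph{reduced} if $c_0=c_1=0$. Let $H$ be the centered Gaussian process with covariance $N\xi(R(X,X'))$. By the Schur product theorem, if $R\succeq0$ then $\nabla\xi(R)\succeq0$, and
\[
\xi_R(P)=\xi(R+P)-\xi(R)-\langle\nabla\xi(R),P\rangle
\]
is a reduced mixture. The Cauchy--Schwarz inequality for $H$ gives
\begin{equation}\label{eq:CS}
\xi(S)^2\le\xi(P)\xi(P')\quad\text{whenever}\quad\begin{pmatrix}P&S\\S^\tp&P'\end{pmatrix}\succeq0 .
\end{equation}

We use two standard facts. First, on any ball of radius $O(\sqrt N)$ the Lipschitz constant of $H$ is $O(\sqrt N)$, in expectation and with probability tending to one. This follows from Dudley's bound applied to the gradient. It also holds for $V_x$ when $\nu$ has compact support. Second, if a Gaussian process has variance at most $v$, then its maximum and its log-partition functions deviate from their means by $t$ with probability at most $2e^{-t^2/2v}$.

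Let $\bQ$ be the $kd\times kd$ Gram matrix of $k$ replicas $X^1,\dots,X^k$. We define
\begin{gather*}
F(\xi,\bQ)=\lim\frac1N\E\log\int e^{H(X^1)+\dots+H(X^k)}\,d\lambda_\bQ,\qquad f(\xi,\bQ)=F(\xi,\bQ)+\frac12\log\det\bQ,\\
g(\xi,R)=\lim\frac1N\E\max_{S_N(R)}H .
\end{gather*}
These limits are taken along a subsequence. Writing $X=OQ^{1/2}$ with $O\in S_N(1)$ shows that the functions involved are locally equicontinuous, so we may assume that they converge locally uniformly for all $k$. We refine the subsequence without comment when a new mixture appears.

We will often use \emph{Laplace's method} in the following form. Suppose the reference measure is rotation invariant, and the Gram matrix satisfies a large deviation principle with rate $\mathcal J$. Cover the Gram matrices by small cells and apply the two facts above. It follows that the partition function restricted to Gram matrices in a compact set has exponential rate at most the supremum of $F-\mathcal J$ over that set. For an open set the rate is at least this supremum. Both statements hold in probability.

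\begin{lem}\label{lem:sub}
Let $\bQ_1,\dots,\bQ_\ell\succ0$ be Gram matrices of groups of replicas. The maximum of $f(\xi,\bQ)$ over all $\bQ\succeq0$ with these diagonal blocks is $\sum_if(\xi,\bQ_i)$. The joint Gram matrix of independent samples from the Gibbs measures on the $S_N(\bQ_i)$ approaches the set of maximizers in probability.
\end{lem}

\begin{proof}
Under $\bigotimes_i\lambda_{\bQ_i}$, the joint Gram matrix is a Wishart matrix conditioned on its diagonal blocks. Its density is proportional to $(\det\bQ)^{N/2-O(1)}$. Apply Laplace's method with $2\mathcal J=\sum_i\log\det\bQ_i-\log\det\bQ$.
\end{proof}

\begin{lem}\label{lem:E}
The limit in \eqref{eq:e} exists, and $0\le e(q,a)\le(|B'(0)||\Omega|\tr q)^{1/2}$. The value $\sE(a)$ is jointly continuous in $a$, in $L$, and in the measure $\lambda\,\nu(d\lambda)$ with respect to total variation.
\end{lem}

\begin{proof}
We have $S_{N_1}(q)\times S_{N_2}(q)\subset S_{N_1+N_2}(q)$. Since $B$ is convex, Slepian's inequality shows that the expected maximum is superadditive in $N$, as in \cite{GT}. The upper bound is the Sudakov--Fernique comparison with linear fields. Fields with spectral measures $\nu_1,\nu_2$ can be coupled to share the component $\nu_1\wedge\nu_2$. By the same bound, the remaining components change $e$ by at most $C(\tr q\int\lambda\,d|\nu_1-\nu_2|)^{1/2}$. Continuity follows because $V^a_x$ has spectral measure $e^{-\lambda a_x}\nu(d\lambda)$, and the supremum in \eqref{eq:e} can be restricted to bounded $q$.
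\end{proof}

\section{The Stability Condition --- Gaussian Comparison}\label{sec:stab}

Let $\zeta$ be a reduced mixture and $A\succ0$. By Lemma~\ref{lem:sub} and Jensen's inequality,
\begin{equation}\label{eq:phi}
\varphi(\zeta,A):=\lim_{k\to\infty}\frac1kF(\zeta,1_k\otimes A)=\inf_k\frac1kF(\zeta,1_k\otimes A)\le F(\zeta,A)\le\frac12\zeta(A).
\end{equation}
Write $\bar\zeta(T)=\zeta(A^{1/2}TA^{1/2})$. We call $(\zeta,A)$ \emph{stable} if $\bar\zeta(\rho)\le\kappa(\rho)$ for all $0\preceq\rho\prec1$. Note that $\kappa(\rho)\ge\|\rho\|^2/2$.

\begin{prop}\label{prop:stab}
The following statements hold.
\begin{enumerate}
\item[(a)] If $(\zeta,A)$ is not stable, then $\varphi(\zeta,A)<\zeta(A)/2$.
\item[(b)] If $(\tau\zeta,A)$ is stable for some $\tau\in(0,1]$, then $\varphi(\zeta,A)\ge\tau\zeta(A)/2$.
\item[(c)] If $(\zeta,A)$ is stable, then $\varphi(\zeta,A')\ge\zeta(A')/2-C\|A'-A\|^2$ for $A'$ near $A$.
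\end{enumerate}
\end{prop}

We work on $S_N(1)$ with $\lambda=\lambda_1$, where $H$ has covariance $N\bar\zeta(R(O,O'))$. The constraint is removed with a matrix of Lagrange multipliers, as in \cite{PT,Ko}.

\begin{lem}\label{lem:sph}
For $\Lambda\succ0$, uniformly in $z\in\R^{N\times d}$,
\[
2\log\int e^{\langle z,O\rangle}d\lambda(O)\le N\big(\tr\Lambda-d-\log\det\Lambda+o(1)\big)+(1+o(1))\tr(z\Lambda^{-1}z^\tp).
\]
\end{lem}

\begin{proof}
Let $W$ be a standard Gaussian $N\times d$ matrix and $\mathcal G=\{\|R(W,W)-1\|\le N^{-1/4}\}$. Write $W=OR(W,W)^{1/2}$, where $O\sim\lambda$ is independent of $R(W,W)$. By symmetry, $\E[W\mid O,\mathcal G]=c_NO$ with $c_N\to1$. Jensen's inequality bounds the integral by $\E[e^{\langle z,W\rangle/c_N}\mid\mathcal G]$. On $\mathcal G$ we have $\tr W(\Lambda-1)W^\tp=N\tr(\Lambda-1)+o(N)$. Subtract half of the left side in the exponent, add half of the right side, and extend the Gaussian integral to all $W$.
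\end{proof}

Given $\rho\succeq0$, put $h=\nabla\bar\zeta(\rho)\succeq0$ and $\theta=\langle h,\rho\rangle-\bar\zeta(\rho)\ge0$. Let $z$ have independent rows with law $N(0,h)$. For $U\subset S_N(1)$ set
\[
Z(U)=\int_Ue^{H(O)-N\bar\zeta(1)/2}d\lambda,\qquad Z'(U)=\int_Ue^{\langle z,O\rangle-N\tr h/2}d\lambda,
\]
and write $Z=Z(S_N(1))$. Convexity gives $\bar\zeta(T)+\theta\ge\langle h,T\rangle$ for all $T$. Add an independent $N(0,N\theta)$ variable to $H$ and apply Kahane's inequality \cite{Ka}. This inequality states that the expectation of a concave function of a normalized partition function decreases when the covariance increases pointwise. For $0<y<1$ we obtain
\begin{equation}\label{eq:kahane}
\E Z(U)^y\le e^{y(1-y)N\theta/2}\,\E Z'(U)^y,\qquad \E\log Z(U)\le\frac{N\theta}2+\E\log Z'(U).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
\textit{Part (a).} Choose $\rho$ with $\bar\zeta(\rho)>\kappa(\rho)$. The first bound in \eqref{eq:kahane} and Lemma~\ref{lem:sph} with $\Lambda=1+h$ give
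\[
\limsup\frac2N\log\E Z^y\le y(1-y)\theta+(1-y)\log\det(1+h)-\log\det(1+(1-y)h).
\]
After division by $1-y$, the right side converges as $y\uparrow1$ to
\[
-\bar\zeta(\rho)+\log\det(1+h)-\tr h(1-\rho)\le\kappa(\rho)-\bar\zeta(\rho)<0 .
\]
Here we used $\log\det K\le\tr K-d$ for $K=(1-\rho)^{1/2}(1+h)(1-\rho)^{1/2}$. Since $\E\log Z\le y^{-1}\log\E Z^y$, it follows that $F(\zeta,A)<\zeta(A)/2$.

\smallskip
\textit{Part (b).} We bound a Franz--Parisi potential in the planted model, following the idea of \cite{EK}. By Jensen's inequality, $\varphi(\tau\zeta,A)$ is nondecreasing in $\tau$. It is therefore enough to prove $\varphi(\zeta,A)\ge\zeta(A)/2$ under the strict assumption that $\bar\zeta(\rho)<\kappa(\rho)$ for $\rho\ne0$.

Let $\pP^*$ be the law of $(H,O^*)$ with density $e^{H(O^*)-N\bar\zeta(1)/2}$ with respect to $\pP\otimes\lambda$. Under $\pP^*$, the marginal of $H$ has density $Z$, and given $H$ the point $O^*$ is a Gibbs sample. Moreover $H(O)=H_0(O)+N\bar\zeta(R(O^*,O))$, where $H_0$ has the original law and is independent of $O^*$.

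Fix $T$ with $\|T\|_{\mathrm{op}}<1$, and let $U=\{O:\|R(O^*,O)-T\|\le\varepsilon\}$. Put
\[
\rho=(T^\tp T)^{1/2},\qquad\rho'=(TT^\tp)^{1/2},\qquad\Lambda=(1-\rho)^{-1}.
\]
On $U$ we have $\langle O^*T\Lambda,O\rangle\ge N\tr\Lambda\rho^2-C_T\varepsilon N$. Apply the second bound in \eqref{eq:kahane} to $H_0$, and then Lemma~\ref{lem:sph} to $z+O^*T\Lambda$. Up to an error $C_T\varepsilon+o(1)$, this bounds $\frac2N\E^*\log Z(U)$ by
\[
2\bar\zeta(T)+\theta-\tr h+\tr\Lambda-d-\log\det\Lambda+\tr h(1-\rho)-\tr\Lambda\rho^2
=2\bar\zeta(T)-\bar\zeta(\rho)-\kappa(\rho).
\]
By \eqref{eq:CS}, $2\bar\zeta(T)\le\bar\zeta(\rho)+\bar\zeta(\rho')$. Also $\kappa(\rho)=\kappa(\rho')$. So the bound is at most $\bar\zeta(\rho')-\kappa(\rho')$, which is negative unless $T=0$. If instead $\|T\|_{\mathrm{op}}=1$, then $\limsup N^{-1}\log\lambda(U)\to-\infty$ as $\varepsilon\to0$, and Markov's inequality gives a negative bound.

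Now fix $\varepsilon>0$ and $k$. By compactness and concentration there is $c>0$ such that, with $\pP^*$-probability tending to one,
\[
Z\le e^{\varepsilon N},\qquad Z\big(\{O:\|R(O^*,O)\|>\varepsilon\}\big)\le e^{-cN}.
\]
We also have $\pP^*(Z<1/N)\le1/N$. Consider the event that $1/N\le Z\le e^{\varepsilon N}$ and that, with Gibbs probability at least $1/2$, all mutual overlaps of $k$ samples have norm at most $\varepsilon$. Because $O^*$ is a Gibbs sample, this event has $\pP^*$-probability tending to one. Its $\pP$-probability is therefore at least $e^{-\varepsilon N}/2$.

On this event, the partition function of $k$ replicas with mutual overlaps at most $\varepsilon$ is at least $e^{kN\bar\zeta(1)/2}/(2N^k)$. By concentration, its exponential rate is at least $k\bar\zeta(1)/2-C_k\sqrt\varepsilon$. Apply Laplace's method and let $\varepsilon\to0$ to get $F(\zeta,1_k\otimes A)\ge k\zeta(A)/2$.

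\smallskip
\textit{Part (c).} Let $H$ now be the process with mixture $\zeta$ on $(\R^N)^\cI$. On mutually orthogonal frames $O^1,\dots,O^k$, consider
\[
H_s=\sum_{\alpha\le k}\Big((1-s)H(O^\alpha A^{1/2})+sH(O^\alpha A'^{1/2})\Big).
\]
Let $\psi(s)$ be its free energy and $Nv(s)$ its variance. Then $\psi$ is convex, $\psi\le v/2$, and $\psi(0)=v(0)/2+o(1)$ by (b). Since $v$ is quadratic in $s$,
\[
\psi(1)\ge2\psi(0)-\psi(-1)\ge\frac{v(1)}2-k\big(\zeta(A)+\zeta(A')-2\zeta(A^{1/2}A'^{1/2})\big)-o(1).
\]
The expression in parentheses is a smooth nonnegative function of $A'$ that vanishes at $A$, so it is $O(\|A'-A\|^2)$. Finally, $v(1)=k\zeta(A')$.
\end{proof}

\section{The TAP Representation}\label{sec:tap}

Fix a mixture $\xi$ and $Q\succ0$. For $0\preceq R\preceq Q$, let $\bQ_R^k=\J_k\otimes R+1_k\otimes(Q-R)$. This is the Gram matrix of $k$ replicas with mutual overlaps $R$. Set
\[
\delta_k(R)=f(\xi,Q)-\frac1kf(\xi,\bQ^k_R),\qquad \delta(R)=\lim_k\delta_k(R)=\sup_k\delta_k(R).
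\]
By Lemma~\ref{lem:sub}, $\delta_k\ge0$ and the limit equals the supremum. In particular $\delta$ is lower semicontinuous. Following \cite{S1,S2}, we call the elements of the compact set $\cM(\xi,Q)=\{\delta=0\}$ \emph{multisamplable}. They satisfy $R\prec Q$, since otherwise $\delta_2(R)=\infty$.

\begin{prop}\label{prop:tap}
For all $0\preceq R\prec Q$, with $A=Q-R$,
\begin{equation}\label{eq:tap}
f(\xi,Q)-\delta(R)=g(\xi,R)+\varphi(\xi_R,A)+\frac12\log\det A .
\end{equation}
Moreover, there is $R\in\cM(\xi,Q)$ for which $\varphi(\xi_R,A)=\xi_R(A)/2$ and $(\xi_R,A)$ is stable.
\end{prop}

We first separate the center of many replicas from their fluctuations. The concentration argument is that of \cite{S1}.

\begin{lem}\label{lem:center}
There are $C,\eta_0>0$, depending only on $\xi$ and $Q$, with the following property. Let $0\preceq R\prec Q$, and let $\bA$ be a Gram matrix of $k$ replicas with diagonal blocks $Q-R$. If $1+\|\bA\|_{\mathrm{op}}\le\eta k$ and $\eta\le\eta_0$, then
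\[
\big|F(\xi,\J_k\otimes R+\bA)-kg(\xi,R)-F(\xi_R,\bA)\big|\le Ck\eta^{1/3}.
\]
\end{lem}

\begin{proof}
A uniform point of $S_N(\J_k\otimes R+\bA)$ can be written as $X^\alpha=m+Y^\alpha$. Here $m=OR^{1/2}$ with $O\sim\lambda_1$, and $Y$ is uniform among the points of $S_N(\bA)$ orthogonal to the columns of $O$. The partition function is $\int e^{kH(m)+W(O)}d\lambda_1(O)$, where
\[
W(O)=\log\int\exp\sum_{\alpha\le k}\big(H(m+Y^\alpha)-H(m)\big)\,dY .
\]
The exponent has variance
\[
N\sum_{\alpha,\alpha'}\big(\xi(R+\bA^{\alpha\alpha'})-\xi(R)\big)\le CN\Big(\Big\|\sum_{\alpha,\alpha'}\bA^{\alpha\alpha'}\Big\|+\|\bA\|^2\Big)\le CNk\|\bA\|_{\mathrm{op}}\le CN\eta k^2 .
\]
The mean $w=\E W(O)$ does not depend on $O$. With $\varepsilon=\eta^{1/3}$, concentration gives
\[
\pP(|W(O)-w|>\varepsilon kN)\le2e^{-cN/\varepsilon}.
\]
For small $\eta_0$ we may take a union bound over an $\varepsilon\sqrt N$-net of $S_N(1)$ of size $(C/\varepsilon)^{dN}$. Two frames at distance at most $\varepsilon\sqrt N$ differ by a rotation within $C\varepsilon$ of the identity in operator norm. Applying this rotation to $Y$ shows that their values of $W$ differ by at most $C\varepsilon kN$. Hence $\sup_O|W(O)-w|\le C\varepsilon kN$ with probability tending to one. A ball of radius $\varepsilon\sqrt N$ has measure at least $(\varepsilon/C)^{dN}$, and $k\ge1/\eta$. So the logarithm of the partition function is $k\max_{S_N(R)}H+w+O(\varepsilon kN)$.

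It remains to compute $w$. For fixed $O$, the process $H(m+\cdot)-H(m)$ on the orthogonal complement of $O$ is the sum of a linear field $\langle z,\cdot\rangle$, with $\E\|z\|\le C\sqrt N$, and a process with mixture $\xi_R$. The linear field changes $w$ by at most $\E\|z\|\,\|\sum_\alpha Y^\alpha\|\le C\sqrt\eta\,kN$.

What is left is the free energy of $(\xi_R,\bA)$ restricted to a subspace of codimension $d$. This restriction does not affect the limit. Indeed, averaging over $O$ and using Jensen's inequality shows that it cannot increase the free energy. Conversely, by rotation invariance, a sample from the unrestricted Gibbs measure is within $o(\sqrt N)$ of the subspace. Projecting onto the subspace and restoring the Gram matrix maps the uniform measure to the uniform measure, and it changes the energy of such points by $o(N)$.
\end{proof}

The next lemma produces a nontrivial multisamplable overlap whenever the free energy is below its annealed value.

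\begin{lem}\label{lem:lsi}
For every mixture $\xi$ and $Q\succ0$, there is $R\in\cM(\xi,Q)$ with
\[
\xi(Q)\xi(R)\ge\big(\xi(Q)-2F(\xi,Q)\big)^2 .
\]
\end{lem}

\begin{proof}
Write $H(X)=\langle\gamma,v(X)\rangle$, where $\gamma$ is a standard Gaussian sequence. Let $Z=\int e^Hd\lambda_Q$, let $\langle\cdot\rangle_G$ be the Gibbs average, and put $p_X=e^{H(X)}/Z$. By rotation invariance, $\E p_X=1$. The Gaussian logarithmic Sobolev inequality \cite{Gr} gives
\[
\E p_X\log p_X\le\tfrac12\E p_X\|v(X)-\langle v\rangle_G\|^2 .
\]
Let $R^{\alpha\alpha'}$ be the overlaps of independent Gibbs samples, and $D_N=\xi(Q)-\E\langle\xi(R^{12})\rangle_G$. Integrating over $X$ gives $\E\langle H\rangle_G-\E\log Z\le ND_N/2$. Gaussian integration by parts gives $\E\langle H\rangle_G=ND_N$. Hence $\E\log Z\ge ND_N/2$, so
\[
\liminf\E\langle\xi(R^{12})\rangle_G\ge c:=\xi(Q)-2F(\xi,Q)\ge0 .
\]

Take a subsequential limit in law of the array $(R^{\alpha\alpha'})$. By Lemma~\ref{lem:sub}, almost surely every finite principal block $\bQ$ of $k$ replicas satisfies $f(\xi,\bQ)=kf(\xi,Q)$. By Fatou's lemma, some such realization also has $\limsup_\alpha\xi(R^{1\alpha})\ge c$. Represent it as the Gram array of $d$-tuples $x^\alpha$ in a Hilbert space. Pass to a subsequence along which the upper limit is attained and $x^\alpha$ converges weakly, and let $R$ be the Gram matrix of the limit.

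Widely spaced terms of this subsequence have Gram matrices tending to $\bQ_R^k$. Thus $\delta_k(R)=0$ for all $k$. Finally, \eqref{eq:CS} with $S=\lim R^{1\alpha}$ gives $c^2\le\xi(Q)\xi(R)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tap}]
For \eqref{eq:tap}, apply Lemma~\ref{lem:center} with $\bA=1_k\otimes A$ and use $k^{-1}\log\det\bQ_R^k\to\log\det A$.

The set $\cM(\xi,Q)$ is nonempty by Lemma~\ref{lem:lsi}. Choose $R$ in it with maximal trace, and suppose that $\varphi(\xi_R,A)<\xi_R(A)/2$. The constants below do not depend on $k$ or $\ell$.

Regard $k$ replicas of $\xi_R$ as a single mixture with self-overlap $1_k\otimes A$. For large $k$, Lemma~\ref{lem:lsi} gives a multisamplable overlap $\bP$ of this system with $\sum_{\alpha,\alpha'}\xi_R(\bP^{\alpha\alpha'})\ge ck$. Since $\xi_R$ is reduced and $0\preceq\bP\preceq1_k\otimes A$, the left side is at most $C\|\bP\|^2\le C'\tr\bP$. Therefore
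\begin{equation}\label{eq:trace}
\frac1k\sum_{\alpha\le k}\tr\bP^{\alpha\alpha}\ge c'>0 .
\end{equation}

Let $\bA=\J_\ell\otimes\bP+1_\ell\otimes(1_k\otimes A-\bP)$. This is a Gram matrix of $k\ell$ replicas, and $\|\bA\|_{\mathrm{op}}\le C\ell$. Since $\bP$ is multisamplable,
\[
f(\xi_R,\bA)=\ell f(\xi_R,1_k\otimes A)\ge k\ell\Big(\varphi(\xi_R,A)+\frac12\log\det A\Big).
\]
Lemma~\ref{lem:center}, the inequality $\det(\J_{k\ell}\otimes R+\bA)\ge\det\bA$, and \eqref{eq:tap} now give
\[
f(\xi,\J_{k\ell}\otimes R+\bA)\ge k\ell\big(f(\xi,Q)-Ck^{-1/3}\big).
\]
Group these replicas by their index $\alpha\le k$. The group $\alpha$ has Gram matrix $\bQ^\ell_{R+\bP^{\alpha\alpha}}$. Applying Lemma~\ref{lem:sub} and letting $\ell\to\infty$, we find
\[
\frac1k\sum_{\alpha\le k}\delta(R+\bP^{\alpha\alpha})\le Ck^{-1/3}.
\]

By \eqref{eq:trace} and $\bP^{\alpha\alpha}\preceq A$, a fixed positive fraction of the indices have $\tr\bP^{\alpha\alpha}\ge c'/2$. One of them has $\delta(R+\bP^{\alpha\alpha})\le C'k^{-1/3}$. A limit point as $k\to\infty$ is multisamplable and has larger trace than $R$, which is a contradiction. So $\varphi(\xi_R,A)=\xi_R(A)/2$, and Proposition~\ref{prop:stab}(a) shows that $(\xi_R,A)$ is stable.
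\end{proof}

\section{Symmetry in Imaginary Time --- Reflection Positivity}\label{sec:rp}

We return to the manifold. Let $n\ge3$ be odd, $b=\beta/n$, and $\cI=\Omega\times\Z_n$. Let $B^n$, $V^n_x$ and $e_n$ be defined with $\nu$ restricted to $[0,n]$. Put $X_{x,j}=u_x(jb)$ and
\[
F_{N,n}=\frac1N\E\log\E_0\exp\Big(b\sum_{x,j}V^n_x(X_{x,j})\Big).
\]
A matrix on $\cI$ is \emph{stationary} if its entries have the form $A_{xy}((j-l)b)$. It is \emph{static} if it equals $q\otimes\J_n$ for some matrix $q$ on $\Omega$. For stationary $A$ and $|\omega|<\pi/b$, write $\hat A(\omega)=b\sum_jA(jb)e^{-i\omega jb}$. The covariance $G_n$ of a row of $X$ is stationary, and
\begin{equation}\label{eq:alias}
\hat G_n(\omega)=\sum_{k\in\Z}\hat G(\omega+2\pi k/b).
\end{equation}
Define $\sE_n$ by \eqref{eq:e}, with $e_n$ in place of $e$ and $L_n=\hat G_n(0)^{-1}$ in place of $L$. For stationary $A\succ0$ with diagonal $a$, set
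\begin{gather*}
\zeta_a(P)=b^2\sum_x\sum_{j,l}B^n_{a_x}(P_{(x,j),(x,l)}),\qquad \sS_n(A)=\frac12\big(\tr G_n^{-1}A-|\cI|-\log\det G_n^{-1}A\big),\\
\sP_n(A)=\beta\sE_n(a)+\frac12\zeta_a(A)-\sS_n(A).
\end{gather*}

\begin{prop}\label{prop:disc}
The following statements hold.
\begin{enumerate}
\item[(a)] If $A\succ0$ is stationary and $(\tau\zeta_a,A)$ is stable for some $\tau\in(0,1]$, then
\[
\liminf_NF_{N,n}\ge\sP_n(A)-(1-\tau)\zeta_a(A)/2 .
\]
\item[(b)] There is a stationary $A\succ0$ such that $(\zeta_a,A)$ is stable, $\limsup_NF_{N,n}\le\sP_n(A)$, and the matrix $A^{-1}-G_n^{-1}+\nabla\zeta_a(A)$ is diagonal.
\end{enumerate}
\end{prop}

On $S_N(Q)$, the Hamiltonian has the law of the process with mixture $\xi^Q$ given by
\[
\xi^Q_{ii'}(r)=b^2B^n\big(\tfrac12(Q_{ii}+Q_{i'i'})-r\big)
\]
if $i,i'\in\cI$ lie over the same site of $\Omega$, and $\xi^Q_{ii'}=0$ otherwise. Its variance is $O(N)$ uniformly in $Q$, so large $Q$ is negligible by Markov's inequality. By Laplace's method, any subsequence has a further subsequence along which
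\begin{equation}\label{eq:calF}
F_{N,n}\to\max_{Q\succ0}\cF(Q),\qquad\cF(Q)=F(\xi^Q,Q)-\sS_n(Q).
\end{equation}
Here $\sS_n(Q)$ is given by the same formula as above.

By Mehler's formula, the Gibbs measure of $X_j=(X_{x,j})_{x\in\Omega}$, $j\in\Z_n$, has density proportional to
\begin{equation}\label{eq:chain}
\prod_{j\in\Z_n}W(X_j)\exp\Big(-\frac12\langle X_j-X_{j+1},D(X_j-X_{j+1})\rangle\Big).
\end{equation}
The matrix $D\succ0$ acts on the index $x$ and depends neither on $N$ nor on the disorder. The weight $W\ge0$ is integrable and does not depend on $j$. Convolution with the Gaussian kernel in \eqref{eq:chain} is a positive operator $\Gamma$, and the partition function is $\tr(\Gamma^{1/2}W\Gamma^{1/2})^n$. Both symmetries come from this representation.

\begin{lem}\label{lem:static}
If $Q$ maximizes $\cF$, then every $R\in\cM(\xi^Q,Q)$ is static.
\end{lem}

\begin{proof}
We use Gaussian domination \cite{FSS}. Replace $X_j-X_{j+1}$ by $X_j-X_{j+1}-h$ on one bond. The partition function becomes $\tr U_h(\Gamma^{1/2}W\Gamma^{1/2})^n$, where $U_h$ is a translation. Since $U_h$ is unitary, the partition function cannot increase. Expanding the square gives, for all $v\in\R^N$ and every realization of the disorder,
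\[
\big\langle\exp v\cdot(X_{x,j}-X_{x,j+1})\big\rangle_G\le e^{C\|v\|^2}.
\]
Take $v$ proportional to $X'_{y,l}$, where $X'$ is an independent sample. For any $\varepsilon,K>0$, the event
\[
\|X'_{y,l}\|^2\le KN,\qquad|(X_{x,j}-X_{x,j+1})\cdot X'_{y,l}|\ge\varepsilon N
\]
then has exponentially small Gibbs probability.

On the other hand, $Q$ is a maximizer and $\delta_2(R)=0$. By Laplace's method, the Gram matrix of $(X,X')$ lies in any given neighborhood of $\bQ^2_R$ with Gibbs probability $e^{-o(N)}$. So $R_{(x,j),(y,l)}$ does not depend on $j$. Since $R$ is symmetric, it does not depend on $l$ either.
\end{proof}

A chessboard estimate applies to observables at a single time, whereas the entries of $Q$ involve two times. We therefore couple the path weakly to auxiliary oscillators whose equal-time overlaps record these entries.

\begin{lem}\label{lem:stationary}
The function $\cF$ has a stationary maximizer.
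\end{lem}

\begin{proof}
\textit{Step 1.} Let $\Delta_n$ be the Laplacian of the cycle $\Z_n$, acting on the time index. Put $K_\alpha=(\alpha-\Delta_n)^{-1}$ for $1\le\alpha\le n$. Let $\phi^\alpha\in(\R^N)^\cI$ be independent Gaussian fields whose rows are independent with covariance $K_\alpha$. For small $\varepsilon>0$, add $\varepsilon\sum_\alpha\langle\phi^\alpha,X\rangle$ to the Hamiltonian. The enlarged system still has the form \eqref{eq:chain}. Integrating out $\phi$ replaces $\cF$ by
\[
\cF_\varepsilon(Q)=\cF(Q)+\frac{\varepsilon^2}2\sum_\alpha\tr K_\alpha Q .
\]
Given $X$, the field $\phi^\alpha$ is shifted by $\varepsilon XK_\alpha$. Hence, given $X\in S_N(Q)$, the vector
\[
o_j=\big(\phi^\alpha_{x,j}\cdot\phi^{\alpha'}_{y,j}/N\big)_{\alpha,\alpha',x,y}
\]
has mean $o_j(Q)=\varepsilon^2\big((K_\alpha QK_{\alpha'})_{(x,j),(y,j)}\big)+o_*$, where $o_*$ does not depend on $j$ or $Q$. Deviations of a fixed size from this mean have exponentially small probability, uniformly over bounded $Q$.

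\smallskip
\textit{Step 2.} For $\eta>0$, let $Z(w_1,\dots,w_n)$ be the enlarged partition function restricted to $\|o_j-w_j\|\le\eta$ for all $j$. It is the trace of the product of the $n$ positive operators $\Gamma^{1/2}W\mathbf 1_{\{\|o-w_j\|\le\eta\}}\Gamma^{1/2}$. H\"older's inequality for traces gives the chessboard estimate \cite{FILS},
\[
Z(w_1,\dots,w_n)\le\prod_jZ(w_j,\dots,w_j)^{1/n}.
\]
Take $w_j=o_j(Q)$, where $Q$ maximizes $\cF_\varepsilon$. The left side has exponential rate $\max\cF_\varepsilon$, and no restricted partition function has a larger rate. So $Z(w_1,\dots,w_1)$ has this rate too. By Step 1 and Laplace's method, some maximizer $Q'$ of $\cF_\varepsilon$ satisfies $\|o_j(Q')-w_1\|\le2\eta$ for all $j$.

The maximizers stay in a compact set. Letting $\eta\to0$ and then $\varepsilon\to0$, we obtain a maximizer $Q$ of $\cF$ such that $(K_\alpha QK_{\alpha'})_{(x,j),(y,j)}$ does not depend on $j$, for all $\alpha,\alpha',x,y$.

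\smallskip
\textit{Step 3.} Cauchy matrices are invertible, so the $K_\alpha$ span all spectral projections of $\Delta_n$. Fix $x,y$ and write
\[
Q_{(x,j),(y,l)}=\sum_{p,p'\in\Z_n}c(p,p')e^{2\pi i(pj+p'l)/n}.
\]
By Step 2, the part of this sum over $\{\pm p\}\times\{\pm p'\}$ is constant on the diagonal $j=l$. Suppose $p+p'\ne0$. Since $n$ is odd, no other pair in this set has sum $p+p'$. Hence $c(p,p')=0$, and $Q$ is stationary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
Let $R=q\otimes\J_n$ with $q\succeq0$. Let $A\succ0$ be any matrix whose diagonal entries $a_x$ do not depend on time, and put $Q=R+A$. The definitions give
\[
(\xi^Q)_R=\zeta_a,\qquad g(\xi^Q,R)=\beta e_n(q,a),\qquad\tr G_n^{-1}R=\beta\tr L_nq .
\]
So \eqref{eq:tap} becomes
\begin{equation}\label{eq:split}
\cF(R+A)\ge\beta\Big(e_n(q,a)-\frac12\tr L_nq\Big)+\varphi(\zeta_a,A)-\sS_n(A),
\end{equation}
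with equality when $R$ is multisamplable. Part (a) follows from \eqref{eq:calF} and Proposition~\ref{prop:stab}(b), after taking the supremum over $q$.

For (b), start from a subsequence that attains the upper limit. Let $Q$ be a stationary maximizer, and let $R$ be given by Proposition~\ref{prop:tap}. By Lemma~\ref{lem:static}, $R$ is static, so $A=Q-R$ is stationary. The pair $(\zeta_a,A)$ is stable, and equality in \eqref{eq:split} gives $\cF(Q)\le\sP_n(A)$.

Finally, let $E$ be symmetric with zero diagonal. By \eqref{eq:split} and Proposition~\ref{prop:stab}(c),
\[
0\ge\cF(Q+sE)-\cF(Q)\ge\frac s2\big\langle\nabla\zeta_a(A)+A^{-1}-G_n^{-1},E\big\rangle-Cs^2
\]
for small $s$ of either sign. Hence the inner product vanishes.
\end{proof}

\section{The Continuum Limit}\label{sec:limit}

We first check that the discretization error is small uniformly in $N$. Throughout this section, $n$ tends to infinity through odd values, and $t_n=b\lfloor t/b\rfloor$.

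\begin{lem}\label{lem:trotter}
We have $\lim_{n}\sup_N|F_N(\beta)-F_{N,n}|=0$.
\end{lem}

\begin{proof}
By Jensen's inequality, replacing $V$ by $V^n$ changes $F_N$ by at most $|\Omega|\beta^2\nu((n,\infty))/2$. Let $Y$ and $Y'$ be the resulting exponent in \eqref{eq:Z} and its Riemann sum, in either order. Write $\Phi(Y)=N^{-1}\E\log\E_0e^Y\ge0$, and let $\eta\in(0,1)$. Gaussian integration by parts gives $\Phi(Y')\le\Phi((1-\eta)Y')+C\eta$. By the inequalities of H\"older and Jensen,
\[
\Phi((1-\eta)Y')\le\Phi(Y)+\frac\eta N\log\E_0\exp\frac{\E(Y-Y')^2}{2\eta^2}.
\]
For a fixed path, $\E(Y-Y')^2\le\beta|B'(0)|\int_0^\beta\|u(t)-u(t_n)\|^2dt$. This bound is a sum of $N$ independent copies of a nonnegative Gaussian quadratic form whose mean tends to zero with $n$. So the last term tends to zero uniformly in $N$. Now let $\eta\to0$.
\end{proof}

Since $n$ is odd, trigonometric interpolation identifies $\R^\cI$ with the subspace of $L^2(\Omega\times[0,\beta))$ spanned by the frequencies $|\omega|<\pi/b$. We use this to compare the two stability conditions. Write $\bar\zeta(\rho)$ for the left side of \eqref{eq:stable}, so that the middle term of \eqref{eq:P} is $\bar\zeta(1)/2$.

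\begin{lem}\label{lem:conv}
Let $A$ be an order parameter, and let $A_n\succ0$ be stationary matrices with diagonals $a^n$. Suppose that $\hat A_n(\omega)\preceq C/(1+\omega^2)$ and $\hat A_n(\omega)\to\hat A(\omega)$ for each $\omega$. Put $\bar\zeta_n(\rho)=\zeta_{a^n}(A_n^{1/2}\rho A_n^{1/2})$, with $\rho$ compressed to $\R^\cI$. Then $A_n(t_n)\to A(t)$ uniformly, $\sE_n(a^n)\to\sE(a)$, and there are $\varepsilon_n\to0$ such that
\[
|\bar\zeta_n(\rho)-\bar\zeta(\rho)|\le\varepsilon_n\|\rho\|_{\mathrm{op}}^2\qquad\text{for all }0\preceq\rho\preceq1 .
\]
\end{lem}

\begin{proof}
Let $v_{x,t}\in L^2$ have Fourier coefficients $\beta^{-1/2}e^{-i\omega t}\hat A(\omega)^{1/2}\mathbf e_x$, where $\mathbf e_x$ is a coordinate vector of $\R^\Omega$. Define $v^n_{x,t}$ in the same way from $\hat A_n$ and $t_n$, using only $|\omega|<\pi/b$. By dominated convergence, $v^n_{x,t}\to v_{x,t}$ uniformly in $t$. This proves the first claim, and the second follows from Lemma~\ref{lem:E}. For the third, we have
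\[
\bar\zeta(\rho)=\sum_x\iint B_{a_x}(\langle v_{x,s},\rho v_{x,t}\rangle)\,ds\,dt,\qquad B_a(r)=r^2\int_0^1(1-y)B''(a-yr)\,dy .
\]
The same formulas hold for $\bar\zeta_n$, with $B^n$, $a^n$ and $v^n$. The claim follows because $B''$ is uniformly continuous and $(B^n)''\to B''$ uniformly on $[0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
By \eqref{eq:alias}, $\hat G_n(\omega)\preceq C/(1+\omega^2)$ for $|\omega|<\pi/b$, and $\hat G_n(\omega)\to\hat G(\omega)$. For stationary matrices, $\sS_n$ is given by the sum that defines $\sS$, restricted to $|\omega|<\pi/b$ and with $\hat G_n$ in place of $\hat G$.

\smallskip
\textit{Lower bound.} Let $A$ be stable. For $|\omega|<\pi/b$ set
\[
\hat A_n=\hat G_n^{1/2}\hat G^{-1/2}\hat A\,\hat G^{-1/2}\hat G_n^{1/2}.
\]
Then $\sS_n(A_n)\le\sS(A)$, and Lemma~\ref{lem:conv} applies. It gives $\bar\zeta_n(\rho)\le(1+2\varepsilon_n)\kappa(\rho)$ for all $0\preceq\rho\prec1$ on $\R^\cI$, and $\bar\zeta_n(1)\to\bar\zeta(1)$. Proposition~\ref{prop:disc}(a) with $\tau=(1+2\varepsilon_n)^{-1}$ and Lemma~\ref{lem:trotter} yield $\liminf_NF_N(\beta)\ge\sP_\beta(A)$.

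\smallskip
\textit{Upper bound.} Let $A_n$ be given by Proposition~\ref{prop:disc}(b). Since $F_{N,n}\ge0$, we have $\sP_n(A_n)\ge0$. The values $\sE_n(a^n)$ are bounded by Lemma~\ref{lem:E}, and $B^n_a(r)\le2B(0)$ for $|r|\le a$. Hence $\sS_n(A_n)$ is bounded. It follows that $C^{-1}\hat G_n\preceq\hat A_n\preceq C\hat G_n$, and along a subsequence each $\hat A_n(\omega)$ converges to some $\hat A(\omega)\succ0$.

Fatou's lemma gives $\sS(A)\le\liminf\sS_n(A_n)$. By Lemma~\ref{lem:conv}, $A$ is stable and $\limsup\sP_n(A_n)\le\sP_\beta(A)$ along this subsequence. Lemma~\ref{lem:trotter} then gives $\limsup_NF_N(\beta)\le\sP_\beta(A)$. Together with the lower bound, this proves \eqref{eq:main} and shows that $A$ is a maximizer. Almost sure convergence follows from Gaussian concentration and the Borel--Cantelli lemma.

\smallskip
\textit{The self-energy equation.} The diagonal matrix in Proposition~\ref{prop:disc}(b) is stationary. Taking Fourier transforms, we find real numbers $\sigma^n_x$ such that
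\[
\hat A_n(\omega)^{-1}=\hat G_n(\omega)^{-1}+\diag\Big(\sigma_x^n+b\sum_j(1-\cos\omega jb)\,(B^n_{a^n_x})'\big((A_n)_{xx}(jb)\big)\Big).
\]
The case $\omega=0$ shows that $\sigma^n_x$ converges. Letting $n\to\infty$ with $\omega$ fixed gives \eqref{eq:SD}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gs}]
Let $\Theta=(L/M)^{1/2}$. By Theorem~\ref{theo:main}, $N^{-1}\log\tr e^{-\beta\cH}$ converges almost surely to
\[
p(\beta)=P(\beta)-\log\det\big(2\sinh(\beta\Theta/2)\big).
\]
The ratio $p(\beta)/\beta$ is nonincreasing. It is at least $-\frac12\tr\Theta$ because $P\ge0$, so it has a finite limit. For $\beta>1$,
\[
e^{-\beta E_N}\le\tr e^{-\beta\cH}\le e^{-(\beta-1)E_N}\tr e^{-\cH}.
\]
Hence every limit point of $E_N/N$ lies between $-p(\beta)/\beta$ and $(p(1)-p(\beta))/(\beta-1)$. Letting $\beta\to\infty$ through the integers completes the proof.
\end{proof}

\end{document}
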